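\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\hi}{h^{\infty}}
\newcommand{\dist}{\operatorname{dist}}

\title{Asymptotic trajectories of KAM tori in the analytic category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 37J40; Secondary 37J51}
\keywords{Arnold diffusion, KAM torus, analytic Hamiltonian, Aubry--Mather theory, asymptotic trajectory}

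\begin{document}
\begin{abstract}
We consider real-analytic systems of two and a half degrees of freedom,
\[
H(q,t,p)=h(p)+f(q,t,p),\qquad (q,t)\in\T^3,\ p\in\R^2,
\]
with $D^2h>0$. Given any two invariant tori of $h$, with arbitrary frequencies, we construct $f$, arbitrarily small on any prescribed bounded complex domain, such that both tori survive and one orbit is asymptotic to the first in the past and to the second in the future. We also show that every analytic Diophantine torus with positive definite torsion, in a system that need not be integrable, acquires homoclinic orbits after an arbitrarily small analytic perturbation. The first result extends to autonomous systems with three or more degrees of freedom, and from four on it needs no convexity.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of Main Results}

Let $\T=\R/\Z$ and consider
\[
H(\theta,p)=h(p)+f(\theta,p),\qquad \theta=(q,t)\in\T^3,\quad p\in\R^2 .
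\]
If $f=O(|p-p^*|^2)$, the torus $\{p=p^*\}$ is invariant and carries the linear flow of frequency $\nabla h(p^*)$. With one degree of freedom less, a Diophantine twist torus is enclosed by other KAM tori and no orbit can converge to it. Here there is no such barrier, and since Arnold's example \cite{Ar} one expects these tori to be typically unstable.

For non-analytic perturbations much is known. Douady \cite{Do} made them Lyapunov unstable in the $C^\infty$ class. Zhang and Cheng \cite{ZC} obtained a single orbit converging to a Diophantine torus, for specially structured $C^r$ perturbations of a convex $h$. Guardia and Kaloshin \cite{GK} found, for a $C^r$-dense set of directions of perturbation, an orbit accumulating on all KAM tori of a Diophantine class. In Gevrey classes, Fayad and Sauzin \cite{FS} constructed unstable KAM tori with doubly exponential escape times, and Fayad, Marco and Sauzin \cite{FMS} an orbit converging to an elliptic fixed point. These works rely on perturbations with small support.

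The first analytic unstable tori are due to Fayad \cite{Fa} and Farr\'e and Fayad \cite{FF}. They do not have definite torsion, a case singled out as difficult in \cite{FS}. The closest result to ours is the recent Theorem C of Fayad, Paradela, Saprykina and Seara \cite{FPSS}: in $d\ge5$ degrees of freedom, for an open dense set of analytic integrable Hamiltonians, a given torus becomes Lyapunov unstable after a small analytic perturbation. In these analytic constructions the escaping orbits lie on nonzero levels of conserved actions, so they cannot converge to the torus.

We obtain convergent orbits in the analytic category, in the lowest possible dimension, and without arithmetic conditions. Write $\T^d_\sigma=\{\theta\in\mathbb C^d/\Z^d:2\pi|\mathrm{Im}\,\theta|<\sigma\}$ and $\hat\nu=(\nu,1)$.

\begin{The}[Main Result]\label{main1}
Let $h$ be real-analytic near a closed disc $\D\subset\R^2$, with $D^2h>0$, and let $p^-,p^+$ be interior points of $\D$, possibly equal. For any $\sigma,\rho,\delta,M>0$ there is a real-analytic $f$, holomorphic with $|f|<\delta$ on $\T^3_\sigma\times\{|p|<\rho\}$, such that $f=O(|p-p^\pm|^M)$ and $h+f$ has an orbit in $\T^3\times(\D\setminus\{p^\pm\})$ with
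\[
p(t)\longrightarrow p^\pm\qquad\text{as }t\to\pm\infty .
\]
The same system has an orbit going in the opposite direction.
\end{The}

For Diophantine tori we can start from a non-integrable system.

\begin{The}\label{main2}
Let $H_*=\omega\cdot p+O(|p|^2)$ be real-analytic and holomorphic on $\T^3_{\sigma_0}\times\{|p|<\rho_0\}$. Assume that $\hat\omega$ is Diophantine and that $\int_{\T^3}\partial_p^2H_*(\theta,0)\,d\theta>0$. For any $\sigma<\sigma_0$ and $M$ there is $\rho>0$ with the following property. For every $\delta>0$ there is a real-analytic $f=O(|p|^M)$, with $|f|<\delta$ on $\T^3_\sigma\times\{|p|<\rho\}$, such that every neighbourhood of the torus $\{p=0\}$ contains an orbit of $H_*+f$ homoclinic to it.
\end{The}

\begin{Cor}\label{main3}
Let $d\ge3$, let $h$ be real-analytic near $p^+\in\R^d$ with $dh(p^+)\ne0$, and suppose that $D^2h(p^+)$ is definite on some $2$-plane in $\ker dh(p^+)$. There is $p^-\neq p^+$ such that, for all $\sigma$ and $M$, $h$ is a limit of real-analytic autonomous Hamiltonians on $T^*\T^d$ which agree with $h$ to order $M$ along the tori $\{p=p^\pm\}$ and have heteroclinic orbits between them in both directions. The convergence is uniform on $\T^d_\sigma$ times any prescribed compact subset of the complex domain of $h$.
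\end{Cor}

The hypothesis holds for all quasi-convex $h$ if $d=3$, and for all isoenergetically non-degenerate $h$ if $d\ge4$. Since $p^-$ is fixed, the size of the instability does not shrink with the perturbation.

\begin{Rem}
We do not prove that instability is generic: our perturbations satisfy infinitely many constraints. Theorem \ref{main2} is proved only in two and a half degrees of freedom, and indefinite torsion is not treated in that dimension.
\end{Rem}

\subsection{Outline of the Proof}

As in \cite{Do,ZC}, the orbit follows infinitely many resonant segments. An analytic term placed on one segment acts on all the others, and this creates three difficulties.

$\bullet$ Harmonics of order $K$ have size $e^{-\sigma K}$. So the order of each segment should be comparable to the lowest order of the resonances it crosses. In Section \ref{plan} we find such a plan for every frequency, using the edges of certain polyhedra.

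$\bullet$ At each strong double resonance we cancel a finite jet of the unwanted harmonics, by one fixed point argument for all of them (Section \ref{normal}). This leaves a Baire space $\X$ of perturbations for which the system is close to an explicit model along the whole plan.

$\bullet$ The invariant circles that block diffusion must be made crossable by perturbations which also move these circles. We control this effect by a maximum principle for differences of weak KAM solutions (Sections \ref{location} and \ref{generic}).

Several ingredients are borrowed. The averaging lemma is a version of P\"oschel's \cite{Po}. The model at a corner is of the non-critical type in the sense of Kaloshin and Zhang \cite{KZ}. Aubry sets are located by a quantitative form of an argument of Bernard \cite{B4}, and Lemma \ref{step} is a localized form of his forcing mechanism \cite{B3}, which develops Mather's \cite{Ma}. Excluding degenerate barriers for all classes at once by counting parameters goes back to Cheng and Yan \cite{CY}. Comparing two bad members of an analytic family is an idea of Gelfreich and Turaev \cite{GT}, and analytic approximation of bump functions is used as in \cite{BT}.

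\subsection{Background on Mather Theory and weak KAM solutions}\label{mather}

We use the following standard facts; see \cite{Ma,B1,B2,B3,CP}. Let $H$ be a time-periodic Tonelli Hamiltonian with Lagrangian $L$ and Mather function $\alpha$. Let $X$ be $\T^3$ or a double cover of it, $X_0\subset X$ the part over $t=0$, and $\phi$ the time-one map. For $c\in\R^2$ the action of a curve in $X$ is $A=\int(L-c\cdot\dot q+\alpha(c))\,dt$. The barrier $\hi(x,x')$ is the lower limit of the minimal action from $x$ to $x'$ as the duration tends to infinity. The Aubry set is $\{x:\hi(x,x)=0\}$, and the relation $\hi(x,x')+\hi(x',x)=0$ divides it into static classes. We identify these sets with their invariant lifts to phase space.

\begin{enumerate}
\item $\hi(x,x'')\le\hi(x,x')+\hi(x',x'')$, with equality for some $x'$ in the Aubry set.
\item The weak KAM solutions $\hi(a,\cdot)$ and $-\hi(\cdot,a)$ are respectively semiconcave and semiconvex in $q$. Their increment along any curve is at most its action, and the curve is called calibrated if equality holds. Every point ends, respectively starts, a calibrated half-orbit. Aubry orbits are calibrated.
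\item Static classes are compact, connected and chain transitive. Every invariant measure on the Aubry set is minimizing. The Aubry set of the cover is the preimage of that of $\T^3$.
\item The function $\alpha$, the static classes and the semi-static orbits are invariant under time-periodic Hamiltonian changes of variables that preserve the Tonelli property \cite{B2}.
\end{enumerate}

Suppose that there are exactly two static classes $S_0\ni a_0$ and $S_1\ni a_1$. The set
\[
\mathcal K_{01}=\{x:\hi(a_0,x)+\hi(x,a_1)=\hi(a_0,a_1)\}
\]
lifts to a compact invariant Lipschitz graph, with a Lipschitz constant controlled by the constants of semiconcavity. It consists of $S_0$, $S_1$ and the semi-static orbits from $S_0$ to $S_1$, and such orbits exist. Let $\HH_{01}$ be the set of their points over $X_0$, and define $\mathcal K_{10},\HH_{10}$ likewise.

In $\mathcal K_{01}$ the pair $(S_1,S_0)$ is an attractor--repeller pair \cite{Co}. Hence there is a continuous proper \emph{transition time} $\mathfrak t:\HH_{01}\to\R$ with $\mathfrak t\circ\phi=\mathfrak t-1$, and $z(t)$ tends to $S_0$ or $S_1$ uniformly as $t-\mathfrak t(z)\to-\infty$ or $+\infty$. One may take $\mathfrak t(z)=\int(\psi(z(t))-1_{t<0})\,dt$, with $\psi=1$ near $S_0$ and $\psi=0$ near $S_1$.

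\begin{defn}
The class $c$ is \emph{passable} if, for some $X$, there are exactly two static classes, and every connected component $\mathcal C$ of the lift of $\HH_{01}$ or $\HH_{10}$ to the universal cover is compact and satisfies $\operatorname{diam}\phi^{-n}\mathcal C\to0$ as $n\to\infty$.
\end{defn}

By (4), this notion is invariant under changes of variables.

\section{Choice of resonant plan and of Fourier coefficients}\label{plan}

We treat both theorems at once by starting from $h+F$, with $h,\D,p^\pm$ as in Theorem \ref{main1}. Either $F=0$, or else $p^\pm=0$ and $F=O(|p|^{6M})$ is holomorphic on a strip wider than $\T^3_\sigma$. Put $\omega^\pm=\nabla h(p^\pm)$ and $p^0_\nu=(\nabla h)^{-1}(\nu)$. For $l\in\Z^3$ write $l=(\bar l,l_3)$. A \emph{resonance} of $\nu$ is a nonzero element of $\Lambda_\nu=\{l\in\Z^3:l\cdot\hat\nu=0\}$, and its \emph{order} is $|l|$.

\begin{Lem}\label{path}
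There is an integer $B$ such that, for arbitrarily large $K_0$, a fixed compact subset of $\nabla h(\operatorname{int}\D)$ contains a simple polygonal line $\Gamma$ as follows. It is a ray tending to $\omega^+$ if $\omega^-=\omega^+$, and otherwise it tends to $\omega^-$ and $\omega^+$ at its two ends. Each edge $I$ has a scale $K=K_I\ge K_0$ and a primitive vector $k_I$ resonant along $I$, and:
\begin{enumerate}
\item[(a)] adjacent edges $I,I'$ are not collinear, and $|k_I|,|k_{I'}|\le BK$;
\item[(b)] the endpoints of $I$ have no resonance of order $\le K$;
\item[(c)] $\dist(I,\omega^\pm)\ge K^{-3}/B$;
\item[(d)] at most $B$ edges have their scale in any interval $[K,2K]$;
\item[(e)] $I$ lies within $B/K$ of $\omega^-$ or $\omega^+$, and none of its points has a resonance of order $\le K$. If $\omega^-\neq\omega^+$, this is only required for $K>BK_0$.
\end{enumerate}
If $\omega^-=\omega^+$, then $B$ depends only on this vector.
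\end{Lem}

\begin{proof}
\emph{Approach to one frequency $\omega$.} Order $\Z^3$ lexicographically by $(l\cdot\hat\omega,l_1,l_2)$. For large $K=2^j$, let $\mathcal E_j$ be the set of positive vectors in the ball $|l|\le K$ that are not sums of two positive vectors of this ball. Every positive vector of the ball is a sum of elements of $\mathcal E_j$. If $e>e'$ in $\mathcal E_j$ were congruent mod $2$, then $e=\frac{e+e'}2+\frac{e-e'}2$ would be such a sum. Hence $\#\mathcal E_j\le8$.

Choose weights $b_e\in\{1,4,\dots,4^{16}\}$ one after another, so that any two of the numbers $e\cdot\hat\omega/b_e$, $e\in\mathcal E_j\sqcup\mathcal E_{j+1}$, differ by a factor at least $2$ or both vanish. Put
\[
Q_j=\{x\in\R^3:e\cdot x\ge b_e\text{ for all }e\in\mathcal E_j\}.
\]
Pass from $Q_j$ to $Q_{j+1}$ by adding the new inequalities one at a time and then deleting the old ones one at a time. All these polyhedra are nonempty, because finitely many positive vectors are all positive on $\hat\omega+(\eta,\eta^2,0)$ for small $\eta>0$. They contain no line, so their $1$-skeleta are connected. Of two consecutive polyhedra, the smaller has its vertices on the $1$-skeleton of the larger. So chosen vertices of $Q_j$ and $Q_{j+1}$ are joined by boundedly many segments in these skeleta, with ends at vertices.

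On such a segment $|x|\lesssim K^2$ by Cramer's rule, and $l\cdot x\ge1$ for all positive $l$ with $|l|\le K$. Project by $\nu=(x_1,x_2)/x_3$. Then $\nu$ has no resonance of order $\le K$. Testing with $l=(n,0,a)$ and $(0,n,a)$, $n\asymp K$, gives $|\nu-\omega|\lesssim1/K$. Two independent constraints $e,e'$ are active along the segment, so $b_{e'}e-b_ee'$ is a resonance of order $\lesssim K$. Moreover
\[
e\cdot\hat\nu/b_e=e'\cdot\hat\nu/b_{e'}=1/x_3\gtrsim K^{-2}.
\]
By the choice of weights this forces $|\nu-\omega|\gtrsim K^{-3}$. Give the projected segment the scale $K$, and keep only the scales $K\ge K_1$.

\emph{A bridge, if $\omega^-\ne\omega^+$.} Each of the two paths starts at a point with two independent resonances of order $\lesssim K_1$ and none of order $\le K_1$. Their angle is therefore bounded below, so one of them, a primitive $k$, has $|k_2|\gtrsim K_1$. Take distinct primes $n_1,n_2\lesssim K_1$ larger than $|k|$. Follow the line of $k$ away from $\omega^\pm$, for a small distance of order one, up to a vertical line $\nu_1=a/n_1$ with
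\[
n_1\nmid a,\qquad \gcd(k_2,\,ak_1+n_1k_3)=1 .
\]
Each prime factor of $k_2$ excludes at most one residue of $a$, so the sieve of Eratosthenes provides $a$ for large $K_1$. The cross product of $k$ and $(n_1,0,-a)$ is primitive. These vectors thus form a basis of the resonance lattice at the point reached, and all its resonances have order $\gtrsim K_1$.

Join the two points reached by a simple staircase with boundedly many sides, on lines $\nu_i=a/n_i$ with $n_i\nmid a$. Let it start and end vertically, stay away from $\omega^\pm$, and not meet the two oblique segments again. At its corners every resonance has $n_1\mid l_1$ and $n_2\mid l_2$. Give the new segments the scale $K_0$, a small constant multiple of $K_1$.

\emph{Conclusion.} Two segments that meet or are collinear have comparable scales. The union of all segments is a connected, locally finite graph. Erase loops, merge consecutive collinear pieces, and give each edge the least scale of its pieces.
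\end{proof}

We fix $B$, put $m=2000B$, take $M$ large, and finally take $K_0$ large. In $K^C$ the exponent depends only on $B$. Constants implied by $\lesssim$ may depend on $h,F,\sigma,\rho,M$, but not on $K_0$, on the edge or on the perturbation.

A \emph{node} of an edge $I$ is a point of $I$ with a resonance $l\notin\Z k_I$ of order $\le100BK_I$. Corners are nodes. The scale $K_v$ of a node $v$ is the least scale of an edge through it. Two resonant lines of order $\lesssim K$ meet at a rational point of denominator $\lesssim K^2$, and two such points are $\gtrsim K^{-4}$ apart. Along $I$, the slope of $l\cdot\hat\nu$ is $0$ or $\gtrsim1/K$; in the first case its value is $\gtrsim 1/K$ in modulus unless $l\in\Z k_I$. Hence, for $|l|\le100BK$,
\begin{equation}\label{div}
\begin{aligned}
|l\cdot\hat v|&\gtrsim K^{-2}&&(v\text{ a node},\ l\notin\Lambda_v),\\
|l\cdot\hat\nu|&\gtrsim K^{-1}\min\{K^{-4},\dist(\nu,\text{nodes of }I)\}&&(\nu\in I,\ l\notin\Z k_I).
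\end{aligned}
\end{equation}

Call $(v,l)$ \emph{marked} if $l$ is a resonance of the node $v$ of order $\le100BK_v$, except when $v$ is interior to an edge $I$ and $l\in\Z k_I$. Let $\Sigma_l$ be the set of $v$ with $(v,l)$ marked. By (e), $v\in\Sigma_l$ implies $K_v\asymp\langle l\rangle:=\max(|l|,K_0)$. Each edge contains at most two points of $\Sigma_l$. So by (d), \emph{$\Sigma_l$ has boundedly many points, at mutual distances $\gtrsim\langle l\rangle^{-4}$.}

Even powers of $|p-p'|$ are read as polynomials. Put
\begin{gather*}
P(p)=K_0^{-2M}|p-p^-|^{2M}|p-p^+|^{2M},\\
f^0=\sum_{k\in\{\pm k_I\}}f^0_k(p)\,e^{2\pi ik\cdot\theta},\qquad f^0_k(p)=\frac{e^{-\sigma|k|}}{|k|}\prod_{v\in\Sigma_k}|p-p^0_v|^m .
\end{gather*}
Enlarge $\rho$ so that $\{|p|<\rho\}$ contains a neighbourhood of $\D$. Let $\mathfrak B$ be the Banach space of $g=\sum g_l(p)e^{2\pi il\cdot\theta}$ with holomorphic coefficients and
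\[
\|g\|=\sup_l\ \langle l\rangle^Me^{\sigma|l|}\sup_{|p|<\rho}|g_l|<\infty .
\]
We study
\[
H_g=h+F+P\,(f^0+g),\qquad \|g\|<2 .
\]
By (d), $\sum_le^{\sigma|l|}\sup|f^0_l+g_l|\lesssim1/K_0$. To apply Mather theory, we extend $h$ to a uniformly convex function with bounded Hessian, and multiply $H_g-h$ by a fixed cutoff $\chi(p)$ equal to $1$ near $\D$. If $F\neq0$ we first shrink $\D$. Then $H_g$ is Tonelli for real $g$.

For $\nu$ on an edge of scale $K$, put $\varpi=P(p^0_\nu)$. By (c) and (e),
\begin{equation}\label{size}
K^{-14M}\lesssim\varpi\lesssim K^{-2M},\qquad |F|\lesssim|P|\asymp\varpi\quad\text{for }|p-p^0_\nu|\le K^{-6}.
\end{equation}

\section{Normal forms and a standard expression of the Hamiltonian}\label{normal}

On a complex ball of radius $r$ with real centre, put $\|Y\|_{r,\varsigma}=\sum_le^{\varsigma|l|}\sup|Y_l|$. The following lemma is proved in the Appendix.

\begin{Lem}\label{average}
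Let $N$ be large, $\sigma/2\le\varsigma\le\sigma$, and $\Lambda\subset\Z^3$ a subgroup. Suppose that $|l\cdot(\nabla h_0,1)|\ge\gamma$ on the ball for $l\notin\Lambda$, $|l|\le N$, and that
\[
\mu:=N^5\|Y\|_{r,\varsigma}/(\gamma r)\le1 .
\]
Then a time-periodic change of variables turns $h_0(p)+Y$ into $h_0+Z+R$ on the ball of radius $r/2$. Here $Z$ depends holomorphically on $Y$, has only harmonics $l\in\Lambda$ with $|l|\le N$, and for these
\[
|Z_l-Y_l|\le\mu\|Y\|_{r,\varsigma}\,e^{-\varsigma|l|},\qquad \|R\|_{r/2,\varsigma/2}\lesssim e^{-\varsigma N/2}\|Y\|_{r,\varsigma}.
\]
The change is a composition of time-one maps of Hamiltonians of total norm $\le2\|Y\|_{r,\varsigma}/\gamma$.
\end{Lem}

We always take $N=100BK$, so that $R=O(e^{-25B\sigma K})$. In every application $r^{-5}\|Y\|_{r,\varsigma}/\gamma$ is small. Cutting off the generating Hamiltonians in $p$ therefore gives a global change $\Phi$, unaltered on the real ball of radius $r/4$, for which the new Hamiltonian $H^\Phi$ is $C^2$-close to $H$.

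\subsection{2-resonant points and admissible perturbations}

Let $E>0$ be a small constant, fixed in Section \ref{location}. At a corner $v$ between edges with vectors $k,k'$ put
\[
V_v=-s+(1+E)s^2,\qquad s=\sin^2(\pi k\cdot\theta)\,\sin^2(\pi k'\cdot\theta).
\]
Its average over $k'\cdot\theta$ is
\[
\bar V=-\tfrac12\sin^2(\pi k\cdot\theta)+\tfrac38(1+E)\sin^4(\pi k\cdot\theta).
\]
At other nodes put $V_v=0$. Let $\eps_v=e^{-10B\sigma K_v}$.

At a node $v$, with $K=K_v$, apply Lemma \ref{average} to $H_g$ with $\Lambda=\Lambda_v$ on the ball of radius $K^{-6}$ about $p^0_v$. By \eqref{div} and \eqref{size}, $\|Y\|\lesssim\varpi$ and $\mu\lesssim K^{C-2M}$. Put $h_v=h+Z_0$, and let $p_v=p_v^0+O(K^{C-2M})$ solve $\nabla h_v(p_v)=v$. Write $j_p$ for the $(m-1)$-jet at $p$. For marked $(v,l)$ define
\[
\mathcal J_{v,l}(g)=j_{p_v}\big[(Z_l-\eps_vV_{v,l})/P\big].
\]
Since $j_{p^0_v}f^0_l=0$, Lemma \ref{average} and Cauchy's estimates give
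\begin{equation}\label{jets}
\mathcal J_{v,l}(g)=j_{p_v^0}g_l+\mathcal N_{v,l}(g),\qquad|\mathcal N_{v,l}(g)|\lesssim K^{C-2M}e^{-\sigma|l|},
\end{equation}
with $\mathcal N_{v,l}$ holomorphic on $\|g\|<2$. The terms $F_l/P$ and $\eps_vV_{v,l}/P$ are exponentially smaller than this bound.

\begin{defn}
The space $\X$ of \emph{admissible} perturbations consists of the real $g$ with $\|g\|<\frac12$ and $\sup\eps_v^{-20}|\mathcal J_{v,l}(g)|<1$. Its metric is
\[
\|g-g'\|+\sup\eps_v^{-20}|\mathcal J_{v,l}(g)-\mathcal J_{v,l}(g')|.
\]
\end{defn}

It is an open subset of a complete metric space, hence a Baire space. We identify $g$ with $H_g$. A trigonometric polynomial will mean a real one whose coefficients are polynomials in $p$.

\begin{Lem}\label{flex}
$\X$ is not empty. There is $C_*$ such that for each $g\in\X$ and all large $n$ the following holds. On the trigonometric polynomials $\gamma$ of degree $\le n$ in $\theta$ with $\|\gamma\|\le e^{-2C_*n}$ there is an analytic map $\gamma\mapsto g(\gamma)\in\X$ such that $\dist(g(\gamma),g)\le e^{C_*n}\|\gamma\|$, and
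\[
\gamma\longmapsto H_{g(\gamma)}-\chi P\gamma
\]
is $e^{-\sigma n/2}$-Lipschitz from $\mathfrak B$ to $C^2$.
\end{Lem}

\begin{proof}
Given jets $J_{v,l}$, Hermite interpolation on $\Sigma_l$ provides polynomials $(\mathcal IJ)_l$, linear in $J$, with these jets at the points $p^0_v$ and of size $\lesssim\langle l\rangle^C\max_v|J_{v,l}|$. By \eqref{jets}, $\|\mathcal I\mathcal N(g)\|\lesssim K_0^{C-M}$. By Cauchy's estimate $\mathcal{IN}$ is $\frac14$-Lipschitz on the unit ball. The solution of $g=-\mathcal{IN}(g)$ is real and small, and satisfies $\mathcal J(g)=0$.

Let $\mathcal I_n$ be $\mathcal I$ applied after setting the data with $K_v<n$ to zero. Solve by contraction
\[
\psi=-\mathcal I_n\big(\mathcal N(g+\gamma+\psi)-\mathcal N(g)\big),
\]
and put $g(\gamma)=g+\gamma+\psi$. A marked pair with $K_v\ge n$ has $|l|>n$, so $\gamma_l=0$ and $\mathcal J_{v,l}(g(\gamma))=\mathcal J_{v,l}(g)$. The other jets move by $O(\|\gamma\|)$, and their weights are at most $e^{200B\sigma n}$. Finally $\psi$ is $1$-Lipschitz in $\gamma$ and has only harmonics $|l|>n$.
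\end{proof}

\subsection{Standard classes along the plan}

\begin{defn}\label{standard}
A pair $(H,c)$ is \emph{standard} if, for some edge $I$ with $K=K_I$ and $k=k_I$, some compactly supported time-periodic Hamiltonian change $\Phi$, and some $0<\eps\le e^{-\sigma K}$,
\[
H^\Phi(\theta,c+\sqrt\eps\,y)=\mathrm{const}+\sqrt\eps\,\nu\cdot y+\eps\big(\tfrac12Qy\cdot y+V(\theta)+R(\theta,y)\big)\qquad(|y|\le K),
\]
where $k\cdot\hat\nu=0$, $\|R\|_{C^2}<K^{-10}$, and $V$ is of one of two kinds:
\begin{itemize}
\item (edge) a convex combination of $-\sin^2(\pi k\cdot\theta)$ and $\bar V$;
\item (corner) $V=V_v$ for an endpoint $v$ of $I$.
\end{itemize}
We require that $\nu$ lie in a fixed bounded set, that $Q$ and $\partial_p^2H^\Phi$ lie strictly between two fixed positive matrices, and that $\Phi$ map the window $|y|\le K$ into $\T^3\times(\operatorname{int}\D\setminus\{p^\pm\})$.
\end{defn}

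For fixed $I,\Phi,\eps,\nu,Q,V$ this is an open condition on $(H,c)\in C^2\times\R^2$.

\begin{Pro}\label{classes}
For every $H\in\X$ there is a continuous path of standard classes which follows each edge $I$ within $O(K_I^{-6})$ of $(\nabla h)^{-1}(I)$.
\end{Pro}

\begin{proof}
Fix $I$ and $k=k_I$. A \emph{chart} is a change $\Phi$, a function $h_1$ that is $C^3$-close to $h$, and a real \emph{centre} $c$ with $k\cdot(\nabla h_1(c),1)=0$, such that
\begin{equation}\label{chart}
H^\Phi=h_1(p)+\eps V(\theta)+O(K^{-20}\eps)\qquad\text{for complex }|p-c|\le e^{-\sigma K_I/3}.
\end{equation}
Here $\eps,V$ are as in Definition \ref{standard}, and the error is measured with two derivatives in real $\theta$. By Taylor's formula, all classes within $O(K^{-20}\sqrt\eps)$ of a centre are standard. In the charts below $\eps\ge e^{-10B\sigma K}$, so the remainders from Lemma \ref{average} are negligible.

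\emph{1-resonance.} Let $\nu\in I$ be at distance $\gtrsim K^{-6}$ from the nodes. Apply Lemma \ref{average} about $p^0_\nu$ with $\Lambda=\Z k$, $r=K^{-10}$ and $\gamma\gtrsim K^{-7}$. There $|f_k^0|\gtrsim K^{-C}e^{-\sigma|k|}$, so
\begin{equation}\label{own}
Z_{\pm k}=Pf^0_k\,\big(1+O(K^{C-M})\big),\qquad|Z_{jk}|\lesssim\varpi e^{-\sigma|jk|}.
\end{equation}
This is a chart with $V=-\sin^2(\pi k\cdot\theta)$ and $\eps=4Pf^0_k(c)$.

\emph{2-resonance.} Take the normal form at a node $v$, with $K=K_v$, and put $d_*=e^{-\sigma K/100}$, so that $d_*^m=\eps_v^2$. For marked $l$, admissibility and the Schwarz lemma give
\begin{equation}\label{marked}
|Z_l-\eps_vV_{v,l}|\lesssim K^C\varpi\, d^me^{-\sigma|l|}\qquad\text{if }|p-p_v|\le2d,\quad d_*\le d\le K^{-6}/10 .
\end{equation}
If $v$ is interior to $I$, the unmarked harmonics satisfy \eqref{own}. Thus every centre of $h_v$ within $d_*$ of $p_v$ has a chart, of the corner kind if $v$ is a corner and of the edge kind otherwise.

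\emph{Transition.} Let $c$ be a centre of $h_v$ with $d=|c-p_v|\in[d_*,K^{-6}/10]$. The vector $\nabla h_v(c)-v$ is parallel to $I$ and has length $\asymp d$. So on the ball of radius $dK^{-3}$ about $c$, the divisors with $l\notin\Z k$, $|l|\le N$, are $\gtrsim d/K$. Apply Lemma \ref{average} again, with $h_0=h_v$, $Y=Z-Z_0$ and $\Lambda=\Z k$. We shall choose $\varsigma$ so that $\|Y\|\lesssim K^C\varpi d^{10}$. The harmonics $jk$, $j\neq0$, then change in total by at most
\begin{equation}\label{second}
K^Cd^{-2}\|Y\|^2e^{-\varsigma|k|}.
\end{equation}

If $v$ is interior, define $\varsigma$ by $e^{-(\sigma-\varsigma)|k|}=d^{10}$. Then $\varsigma\ge\sigma/2$, and \eqref{own}, \eqref{marked} give the bound on $\|Y\|$. The quantity \eqref{second} is $\lesssim K^C\varpi^2d^8e^{-\sigma|k|}$, which is negligible beside $Z_k$.

If $v$ is a corner, take $\varsigma=\sigma$. Then $\|Y\|\lesssim K^C\varpi d^m+e^{-6B\sigma K}$. Let $f^1_k$ be $f^0_k$ with the factor $|p-p^0_v|^m$ replaced by $|p-p_v|^m$. The function $(Z_k-\eps_vV_{v,k})/P-f_k^1$ is $O(K^{-M}e^{-\sigma|k|})$ on the ball of the first normal form, and its jet at $p_v$ is at most $\eps_v^{20}$. By the Schwarz lemma, near $c$,
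\[
Z_{\pm k}-\eps_vV_{v,\pm k}=Pf_k^1\,\big(1+O(K^{C-M})\big).
\]
The resonant potential is therefore $\eps_v\bar V-4Pf^1_k\sin^2(\pi k\cdot\theta)$ up to a constant, and we take $\eps=\eps_v+4Pf^1_k(c)$. The quantity \eqref{second} is
\[
\lesssim K^C\big(\varpi^2d^{2m-2}e^{-\sigma|k|}+d_*^{-2}e^{-12B\sigma K}\big),
\]
which is negligible beside $\eps$. In both cases the centre moves by $O(d^{10})$ and we obtain a chart of the edge kind.

\emph{Matching.} Let $v,v'$ be the ends of $I$. We have found a centre on each line of direction $\bar k$ between $p_v$ and $p_{v'}$. Each chart also provides centres on nearby lines, depending continuously on the line. The point $p_v$ is a centre for both edges at $v$. It remains to join two centres $c_1,c_2$ lying on the same line. Let $h_i,\eps_i$ belong to their charts, with $\eps_1\ge\eps_2$.

Since $\min_\theta H^\Phi(\theta,p)\le\alpha(p)\le\max_\theta H^\Phi(\theta,p)$, we have $\alpha=h_i+O(\eps_i)$ on the real ball \eqref{chart}. Parametrize the line by $c_1+\xi\bar k$. The uniformly convex function $h_i+k_3\xi$ is minimal at $c_i$. So the minimizers of the convex function $\alpha+k_3\xi$ are within $O(\sqrt{\eps_i})$ of $c_i$, and $|c_1-c_2|\lesssim\sqrt{\eps_1}$. Consequently $h_1-h_2=O(\eps_1)$ within distance $K^{20}\sqrt{\eps_1}$ of $c_1$. Third derivatives are bounded, so a symmetric difference quotient gives $|\nabla(h_1-h_2)(c_1)|\lesssim K^{-20}\sqrt{\eps_1}$. Hence $|c_1-c_2|\lesssim K^{-20}\sqrt{\eps_1}$, and the segment $[c_1,c_2]$ is standard.
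\end{proof}

\section{Location of Aubry sets and normal hyperbolicity}\label{location}

Fix a standard pair and work with $H^\Phi$. Put $\nu_0=\nu$ in the edge case and $\nu_0=v$ in the corner case. Use the position $x=KQ^{-1/2}(q-\nu_0t)$, the time $\tau=K\sqrt\eps\,t$ and the momentum $Q^{1/2}y$, again called $y$. The class $c$ becomes $0$. The Hamiltonian is uniformly convex, and for $|y|\ll K$ it is $O(K^{-10})$-close in $C^2$ to
\[
\tfrac12|b+y|^2+V(x),\qquad b=Q^{-1/2}(\nu-\nu_0)/\sqrt\eps .
\]
The torus $\LL=\{k\cdot\theta=0\}\subset\T^3$ appears as a family of lines parallel to $b$. Near one of them let $x_1$ be the normal and $x_2$ the tangential coordinate. In the corner case $b$ may be arbitrarily large, and $V$ has nondegenerate maxima of height $E$ on the closed curves $\{s=1\}$, which we call \emph{peaks}. By Lemma \ref{path}(a),(b), the angle of $k,k'$ is bounded below and the index of $\Z k+\Z k'$ in $\Lambda_v$ is bounded. So $V(x)$ ranges in a compact family and there are boundedly many peaks.

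The \emph{$\kappa$-tube} is the $\kappa$-neighbourhood of $\LL\times\{y=0\}$.

\begin{Lem}\label{locate}
Let $\kappa>0$, and let $K_0$ be large.
\begin{enumerate}
\item[(i)] On $\T^3$ and its double covers, calibrated half-orbits have $|y|\le C_0$, and weak KAM solutions are $C_0$-Lipschitz and $C_0$-semiconcave or semiconvex in $x$. The constant $C_0$ is independent of $\kappa$ and of the standard pair.
\item[(ii)] The Aubry set lies in the union of the $\kappa$-tube and the $\kappa$-neighbourhoods of the equilibria $\{s=1,\ y=-b\}$. In the corner case it meets the tube only if $|b|^2\ge E$.
\end{enumerate}
\end{Lem}

\begin{proof}
In the edge case put $u=0$ and $\alpha_0=0$. In the corner case put
\[
\alpha_0=\max(\tfrac12|b|^2,E),\qquad u=-\min(1,4E/|b|^2)\,\chi_1(s)\;b\cdot(x-x_*).
\]
Here $\chi_1=0$ for $s\le\frac12$, $\chi_1=1$ for $s\ge\frac34$, and $x_*$ is the peak in the component of $\{s>\frac12\}$ containing $x$. Let $G=\alpha_0-\frac12|b+du|^2-V$. In the edge case $G=-V\ge0$. In the corner case $|b|\,|du|+|du|^2\lesssim E$, so for small $E$, which we now fix,
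\[
G\ge\begin{cases}(\alpha_0-\frac12|b|^2)+s/3,&s\le\frac12,\\ 1/10,&\frac12\le s\le\frac34,\\ \min(\alpha_0-E,E)+(1-s)/2,&s\ge\frac34.\end{cases}
\]
The critical value is $\alpha_0+O(K^{-10})$. The upper bound comes from $u$, and the lower bound from moving along $\LL$ with velocity $b$ or resting at a peak. Let $w$ be a weak KAM solution and $\psi=w-u$. By uniform convexity, along a calibrated orbit
\begin{equation}\label{lyap}
d\psi/d\tau\ge c_0|y-du|^2+G-O(K^{-10}).
\end{equation}

Call $\LL$ \emph{active} if $\alpha_0-\frac12|b|^2\le K^{-8}$, and call the peaks active if $\alpha_0-E\le K^{-8}$. At least one of these holds. On each active component $\psi$ oscillates by $O(K^{-2})$. For a peak, rest on it for one period, which is exponentially short in $\tau$. For $\LL$, the lattice $k^\perp\cap\Z^3$ has covering radius $O(K)$. So any two points are joined within $\LL$ in time about $K^6$ with velocity $b+O(K^{-4})$, at cost $O(K^{-2})$.

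Any point can be joined to and from any active component at bounded cost, also in a double cover. Thus $\psi$ has bounded oscillation. Since $|dy/d\tau|\lesssim1$ in the window, \eqref{lyap} bounds $y$ on calibrated half-orbits. Varying these over a unit of time gives the rest of (i).

Next, if $\int_0^1(|y-du|^2+G)\,d\tau\to0$ along a sequence of such orbits, they approach the sets described in (ii), uniformly on $[0,1]$. If $b$ is bounded, a limit orbit has $y=du$ and $G=0$. In the corner case it rests at a peak or moves in $\{s=0\}$ with velocity $b$, where $|b|^2\ge2E$, and then it lies on $\LL$. The edge case is immediate. If $|b|\to\infty$, then $du\to0$ and so $y\to0$. Then $x_1$ is almost constant while $x_2$ equidistributes, and the mean of $G$ forces $x_1\to0$.

Let $\Theta$ be the time-one map in $\tau$ on the Aubry set. Suppose that an Aubry point $z$ violates (ii). Then $\psi(\Theta z)-\psi(z)\ge\beta$, for some $\beta>0$ depending only on $\kappa$. Take $\kappa'\ll\beta$. The values of $\psi$ within $\kappa'$ of the active components lie in boundedly many intervals of length $O(\kappa')$. Choose a level $a\in(\psi(z),\psi(\Theta z))$ at distance more than $\kappa'$ from these intervals.

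At an Aubry point with $|\psi-a|\le\kappa'$, either the above integral is bounded below in terms of $\kappa'$, or the orbit stays near an inactive component, where $G\ge K^{-8}$. In both cases $\psi\circ\Theta>\psi$. At all Aubry points $\psi\circ\Theta\ge\psi-O(K^{-10})$. So $\Theta$ maps $\{\psi\ge a\}$ into $\{\psi>a\}$. The point $z$ enters this trapping region from outside, which contradicts chain recurrence.
\end{proof}

The equilibria are uniformly hyperbolic. For small $\kappa$, exactly one orbit stays near each of them, and it is a hyperbolic periodic orbit with rotation vector $v$. We call it a \emph{peak orbit}.

For a lifted orbit $z$ in the tube, write $z_2$ for its $x_2$-coordinate.

\begin{Lem}\label{cone}
If $\kappa$ is small and the tube meets the Aubry set, there are $C,\lambda>0$ as follows. Let $z,z'$ be orbits of the Aubry set, or of one set $\mathcal K_{ij}$, lying in the same lift of the $2\kappa$-tube for $\tau\le\tau_0$. Put $\zeta=z-z'$ and $\xi=z_2-z_2'$.
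\begin{enumerate}
\item[(i)] If $\xi(\tau_1)=0$ for some $\tau_1\le\tau_0$, then $|\zeta(\tau)|\le Ce^{\lambda(\tau-\tau_0)}$ on $[\tau_1,\tau_0]$.
\item[(ii)] $|\zeta(\tau)|\le C|\xi(\tau)|+Ce^{\lambda(\tau-\tau_0)}|\zeta(\tau_0)|$ for $\tau\le\tau_0$. For Aubry orbits, $|\zeta|\le C|\xi|$.
\end{enumerate}
The same holds with time reversed.
\end{Lem}

\begin{proof}
On $\LL$ we have $\nabla V=0$ and $D^2V=\operatorname{diag}(-a(x_2),0)$ with $a\ge0$. So $\zeta$ solves a linear system whose matrix is $O(\kappa)$-close to that of
\[
\xi_1''=a(z_2(\tau))\,\xi_1,\qquad \xi_2''=0 .
\]
Either $a$ is a positive constant, or $z_2$ moves at speed $|b|+O(\kappa)$ with $|b|^2\ge E$. So the integral of $a$ over unit time intervals is bounded below. The unit time matrices of the first equation have determinant one and entries bounded below, and this equation is uniformly hyperbolic.

Extend the coefficients beyond $\tau_0$ with constant $a>0$. Roughness of exponential dichotomies \cite{Cop} gives an invariant splitting $\zeta=\zeta^s+\zeta^c+\zeta^u$, with bounded projections $O(\kappa)$-close to the unperturbed ones. The part $\zeta^u$ decays backward and $\zeta^s$ forward at rate $3\lambda$, while $\zeta^c$ varies at rate at most $\lambda$. The normal coordinates of $\zeta^c$ are $O(\kappa|\zeta^c|)$.

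Since $\zeta$ grows at most linearly in the past, $\zeta^s=0$. By the graph property and Lemma \ref{locate}(i), $|\zeta|\lesssim|\xi|+|\zeta^u|+\kappa|\zeta|$. Hence
\begin{equation}\label{graph}
|\zeta|\lesssim|\xi|+|\zeta^u| .
\end{equation}
This gives (ii), as $\zeta^u=0$ for Aubry orbits. If $\xi(\tau_1)=0$, then $|\zeta^c|\lesssim|\zeta^u|$ at $\tau_1$, and therefore at all later times. The normal coordinates of $\zeta(\tau_0)$ are bounded, so $|\zeta^u(\tau_0)|\lesssim1+\kappa|\zeta^u(\tau_0)|$. This gives (i).
\end{proof}

We fix $\kappa$ small in terms of $C_0$ and of these hyperbolicity constants, and return to the time $t$. By (ii), the Aubry set in the tube is a graph over $(x_2,t)$, and its lifted orbits are totally ordered. Its return map extends to a circle homeomorphism, and Poincar\'e's theory leaves two cases.
\begin{itemize}
\item \emph{Rational.} All ergodic measures in the tube are periodic, with the same rotation vector.
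\item \emph{Irrational.} There is one invariant measure. There is a continuous monotone \emph{phase} $\vartheta$ from the lifted Aubry orbits onto $\R$, with $\vartheta(\bar z+n)=\vartheta(\bar z)+\ell(n)$, where $\ell:k^\perp\cap\Z^3\to\R$ is an injective homomorphism.
\end{itemize}

\section{Generic diffusion mechanism and local connecting orbits}\label{generic}

The following condition holds on a residual subset of $\X$; see the Appendix.

\medskip
\noindent{\bf (N)} No periodic orbit in $\T^3\times(\operatorname{int}\D\setminus\{p^\pm\})$ has the multiplier $1$ at its least period. Distinct such orbits with the same rotation vector have distinct mean actions.
\medskip

Under (N), the Aubry set of a standard pair carries at most one ergodic measure in the tube and contains at most one peak orbit. If both occur, take $X=\T^3$. Otherwise take the double cover on which $k\cdot\theta$ is defined mod $2$; there the tube and the peak orbits split into two copies. Each static class is connected and carries a measure. So in all cases $X$ has exactly two static classes $S_0,S_1$. Their labelling is arbitrary, and we write $\HH=\HH_{01}$.

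\subsection{Ties and their removal}

\begin{defn}
A standard pair with two static classes in $X$ has a \emph{tie} if one of the following holds, possibly after exchanging past and future.
\begin{itemize}
\item[\bf(T1)] $\HH$ contains $25$ distinct orbits, any two of which are exponentially asymptotic in the past after an integer time shift, and likewise in the future.
\item[\bf(T2)] $X$ is the double cover, and $S_0$ lies in a tube and is a graph over all $(x_2,t)$. There are compact sets $\mathcal F_1,\dots,\mathcal F_{25}\subset\HH$, no two meeting the same orbit, and a constant $C$ with this property. For every orbit $\bar z$ of $S_0$ and every $i$, each interval of length $C$ contains an integer $n$ such that some $z\in\mathcal F_i$ satisfies $\dist(z(t),\bar z(t+n))\le Ce^{t/C}$ for $t\le0$.
\end{itemize}
\end{defn}

\begin{Pro}\label{ties}
The set of $H\in\X$ having a tie at some standard class is meagre.
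\end{Pro}

\begin{proof}
In case (T1) let $\mathcal F_i$ be one point of the $i$-th orbit. Distinct orbits of $\HH$ project to distinct orbits over $\T^3$, because the deck map exchanges $\HH_{01}$ and $\HH_{10}$. So there are sets $O_i'\Subset O_i\Subset\T^3\times(\operatorname{int}\D\setminus\{p^\pm\})$, finite unions of rational balls, such that:
\begin{itemize}
\item orbits from $\mathcal F_i$ lie in $O'_i$ for $0\le t\le1/C$ and never meet $O_j$ for $j\ne i$;
\item the Aubry set meets no $O_j$.
\end{itemize}
In case (T2), orbits from $\mathcal F_i$ are within $Ce^{-t/C}$ of $S_1$ for $t\ge0$. This follows from Lemma \ref{cone}(i), since $S_1$ is a full graph.

The space $C^2\times\R^2$ is separable, so countably many data in Definition \ref{standard} cover all standard pairs. Fix these data, a small ball containing $c$, the space $X$, the kind of tie, the copy of the tube in (T2), the sets $O_i',O_i$, and an integer $C$ controlling all constants, rates and shifts. It suffices to show that the set $\mathcal B$ of Hamiltonians with such a tie is nowhere dense. Implied constants may now depend on the data. Suppose that $\mathcal B$ is dense near some point of $\X$.

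\emph{Two comparable systems.} Choose trigonometric polynomials $\varphi_i$ with $\varphi_i\ge1$ on $O_i'$, and $|\varphi_i|\le\frac12$ outside $O_i$ on the support of $\chi$. Let $\delta\to0$ and $D=\lceil\sqrt{\log(1/\delta)}\rceil$. Let $T\asymp\log(1/\delta)$ be an integer with $e^{-T/C}\le\delta^3$. Apply Lemma \ref{flex}, with $n$ a large multiple of $D$, to
\[
\gamma_a=\sum_{i=1}^{25}a_i\varphi_i^{2D},\qquad a\in\delta^2\Z^{25}\cap[0,\delta]^{25}.
\]
This gives at least $\delta^{-25}$ Hamiltonians within $e^{O(D)}\delta$ of the given point. Move each of them into $\mathcal B$ by a change of size at most $\delta^3$, and select a tie for it.

To each we attach at most eight bounded numbers: $c$, $\alpha(c)$, and at most five more, specified below. There are only $O(\delta^{-24})$ boxes of side $\delta^3$. So for two parameters $a\ne a'$ these numbers agree up to $O(\delta^3)$. Objects of the second system carry a prime. Translate momenta and subtract constants so that both classes and both critical values are zero. Put $\Delta=\max|a_i-a_i'|\in[\delta^2,\delta]$. Then, uniformly,
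\[
H'-H=\sum(a_i'-a_i)\chi P\varphi_i^{2D}+O(4^{-D}\Delta),\qquad \Delta_1:=\|H'-H\|_{C^1}\le e^{O(D)}\Delta .
\]
Both $4^{-D}\Delta T$ and $\Delta_1^2T$ are $o(\Delta)$. Along an orbit of $H$ we have $L'-L=-(H'-H)+O(\Delta_1^2)$. So for segments $z$ of duration $O(T)$,
\begin{equation}\label{action}
A'(z)-A(z)=\begin{cases}o(\Delta)&\text{in the Aubry set of }H,\\ (a_i-a'_i)J(z)+o(\Delta)&\text{if }z(0)\in\mathcal F_i,\end{cases}
\end{equation}
where $J(z)\gtrsim1$ provided the segment contains the times $[0,1]$. We claim that for each $i$ there is such a segment with
\begin{equation}\label{claim}
A'(z)-A(z)\ge-o(\Delta).
\end{equation}
Then $a_i'-a_i\le o(\Delta)$. By symmetry $|a_i-a_i'|=o(\Delta)$ for all $i$, a contradiction.

\emph{Proof of \eqref{claim} for (T1).} Let $w=\hi(a_0,\cdot)$ with $a_0\in S_0$, and let $x^\pm\in X_0$ be the positions of the first orbit at times $\pm T$. The five numbers are the coordinates of $x^\pm$ and $w(x^+)-w(x^-)$. Each of the $25$ orbits has a $w$-calibrated segment $z$ with ends $O(\delta^3)$-close to $x^\pm$. Hence
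\[
A'(z)\ge w'(x^+)-w'(x^-)-O(\delta^3)\ge A(z)-O(\delta^3).
\]

\emph{Proof of \eqref{claim} for (T2).} Let $\iota$ be the deck map and $a_0\in S_0$. The additional number is $\beta=\hi(a_0,\iota a_0)$. Put $w=\hi(a_0,\cdot)$ and $u=-\hi(\cdot,a_0)$, so that $w\ge u$ with equality on $S_0$. Let $\mu$ be the minimum of $u'-u$ on $S_0$. It is attained on an orbit $\bar z$ at a time $t_0\in[0,1)$. We write $\bar x$ for the position of $\bar z$.

Along $\bar z$, the increment of $u$ is $A$, and that of $u'$ is at most $A'=A+o(\Delta)$. But $u'-u$ cannot fall below $\mu$. So on any fixed interval $[t_0,t_0+C']$,
\begin{equation}\label{max}
(u'-u)(\bar x(t))=\mu+o(\Delta),
\end{equation}
and $\bar z$ is calibrated by $u'$ up to an error $e=o(\Delta)$.

We show that \eqref{max} also holds with $w'-w$. Use the rescaled variables at time $t$, where $\bar z=(\bar x,\bar y)$. Let $(x',y')$ be the point of $S_0'$ with the same $x_2$. Varying the starting point of a unit segment of $\bar z$ gives
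\[
u'(\bar x+\eta)\ge u'(\bar x)+\bar y\cdot\eta-e-C_1|\eta|^2-O(\Delta_1|\eta|).
\]
Here and below $C_1$ denotes a constant independent of $\kappa$ and of the data. The semiconvex function $u'$ touches the semiconcave function $w'$ from below at $x'$, so
\[
|u'(x)-u'(x')-y'\cdot(x-x')|\le C_1|x-x'|^2 .
\]
Taking $|\eta|=\sqrt e+|\bar x-x'|$, we obtain
\[
|\bar y-y'|\le C_1|\bar x-x'|+O(\sqrt e+\Delta_1).
\]
On the other hand, both orbits stay in the tube for all time. Their difference solves the linear system of Lemma \ref{cone} with a forcing term $O(\Delta_1)$, and grows at most linearly. Its hyperbolic parts are therefore $O(\Delta_1)$, and
\[
|\bar x-x'|\le C_1\kappa\big(|\bar x-x'|+|\bar y-y'|\big)+O(\Delta_1).
\]
As $\kappa$ is small, $|\bar x-x'|^2\lesssim e+\Delta_1^2=o(\Delta)$. Thus $(w'-u')(\bar x)=o(\Delta)$, as required.

Now apply (T2) to $\bar z$ with $n\in[T+1,T+1+C]$. We get $z\in\mathcal F_i$, with position $x$, such that
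\[
(w'-w)(x(-T))\le\mu+o(\Delta).
\]
The point $\iota x(T)$ is $O(\delta^3)$-close to $S_0$, so $(u'-u)(\iota x(T))\ge\mu-o(\Delta)$. For the segment over $[-T,T]$ we have
\[
w(x(-T))+A(z)-u(\iota x(T))=\beta,\qquad w'(x(-T))+A'(z)-u'(\iota x(T))\ge\beta' .
\]
On subtracting, $\mu$ cancels and \eqref{claim} follows.
\end{proof}

\begin{Pro}\label{pass}
If $H$ satisfies {\rm(N)} and the standard pair $(H,c)$ has no tie, then $c$ is passable.
\end{Pro}

\begin{proof}
\emph{Both measures are periodic.} We show that every $z\in\HH$ converges exponentially in the past to the periodic orbit $O\subset S_0$. This is clear for a peak orbit.

In the tube, $z_2-O_2$ is bounded in the past. Otherwise $z_2$ would cross translates of $O$ that are arbitrarily far away at a fixed time, against Lemma \ref{cone}(i). Compare $z$ with its translate by one period of $O$. By the same lemma, the difference of their $x_2$-coordinates is exponentially small or has a constant sign in the far past. In both cases $z_2-O_2$ converges along each backward progression whose step is the period. So the $\alpha$-limit set of $z$ consists of periodic Aubry orbits, and $z$ converges to a lift of $O$.

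Suppose the convergence is not exponential. Then the central part of $\zeta=z-O$ is nonzero and dominates in the past. By \eqref{graph}, $|\zeta|\lesssim|\xi|$ there. Normalized translates of $\pm\zeta$ accumulate on a central solution of the variational equation along $O$ with $\xi>0$ at all times. Its values at multiples of the period satisfy $\xi_{j+1}+\xi_{j-1}=\mathrm{tr}\cdot\xi_j$, where $\mathrm{tr}$ is the trace of the symplectic monodromy on the central plane. Positivity for all $j\in\Z$ forces $\mathrm{tr}\ge2$, and (N) excludes equality. So $O$ is hyperbolic and the convergence is exponential after all.

The same argument applies in the future. As (T1) fails, $\HH$ consists of finitely many orbits, and its components are points.

\emph{Some class is irrational.} Then each class is irrational or is a peak orbit. Work in a component $\mathcal C$ of the lift of $\HH$. All its orbits come from the same lifted tube or peak orbit. If $S_0$ is irrational, define
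\[
\vartheta^-(z)=\inf\{\vartheta(\bar z):\ \bar z\subset S_0,\ \bar z_2(t)\ge z_2(t)\text{ for arbitrarily negative }t\}.
\]
By Lemma \ref{cone}(i), this is finite, and for $t\le\mathfrak t(z)-C$
\begin{equation}\label{sandwich}
\begin{aligned}
z_2(t)&\le\bar z_2(t)+Ce^{\lambda(t-\mathfrak t(z))}&&\text{if }\vartheta(\bar z)>\vartheta^-(z),\\
z_2(t)&\ge\bar z_2(t)-Ce^{\lambda(t-\mathfrak t(z))}&&\text{if }\vartheta(\bar z)<\vartheta^-(z).
\end{aligned}
\end{equation}
Aubry orbits with different phases stay a positive distance apart, so $\vartheta^-$ is continuous. If $S_1$ is irrational, define $\vartheta^+$ symmetrically.

\emph{The phases are constant on every continuum $\mathcal F\subset\mathcal C$.} Suppose that $\vartheta^-(\mathcal F)$ contains an open interval $J$, and let $\vartheta(\bar z)\in J$. By \eqref{sandwich} and connectedness, at each very negative time some orbit of $\mathcal F$ has the same $x_2$ as $\bar z$. By Lemma \ref{cone}(i) and compactness, there is $z\in\mathcal F$ with
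\[
|z(t)-\bar z(t)|\le Ce^{\lambda t}\quad(t\le0),\qquad\vartheta^-(z)=\vartheta(\bar z),
\]
where $C$ depends only on $\mathcal F$. If $S_1$ is a peak orbit, apply this to infinitely many translates of one $\bar z$ to obtain (T1).

Otherwise $X$ is the double cover. In the far past, $\mathcal F$ is uniformly close to $S_0$ and covers the $x_2$-interval between two fixed orbits with distinct phases in $J$. As the rotation is irrational, $S_0$ is a full graph. Choose $25$ points of $J$ that are distinct modulo the image of $\ell$, and small closed intervals $J_i$ around them. Put $\mathcal F_i=\mathcal F\cap(\vartheta^-)^{-1}(J_i)$. Only finitely many translations carry an orbit of $\mathcal F$ to another one. So for small $J_i$, no two $\mathcal F_i$ meet the same orbit in $X$. An irrational rotation visits $J_i$ with bounded gaps, and (T2) holds. Both conclusions are excluded. The case of $\vartheta^+$ is symmetric.

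\emph{Compactness.} Fix a value of $\vartheta^-$. Let $r_n$ be the length, at time $n\in\Z$, of the interval separating the Aubry orbits of smaller phase from those of larger phase. These intervals project to the torus with disjoint interiors, so $r_n\to0$ as $|n|\to\infty$. By \eqref{sandwich}, two orbits with this phase and with transition times $\ge t_0+C$ satisfy
\begin{equation}\label{gap}
|z_2(n)-z_2'(n)|\le r_n+Ce^{\lambda(n-t_0)}\qquad(n\le t_0).
\end{equation}

Suppose that $\mathcal C$ is not compact. By boundary bumping, it contains an increasing sequence of continua whose union is not relatively compact. The phases are constant on this union. So $\mathfrak t$ is unbounded on it, by \eqref{gap}, or directly if $S_0$ is a peak orbit. There are then integers $n_j$ with $|n_j|\to\infty$, and subcontinua $\mathcal C_j$ on which $|\mathfrak t-n_j|$ takes exactly the values in $[0,1]$.

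After translations, a subsequence of $\phi^{n_j}\mathcal C_j$ converges to a continuum in the lift of $\HH$ on which $\mathfrak t$ is not constant. In the limit, the term $r_n$ disappears from \eqref{gap} and from its forward analogue. By Lemma \ref{cone}(ii), all orbits of the limit continuum are exponentially asymptotic to one another at an irrational end. At a peak end this is automatic. We obtain (T1), a contradiction.

So $\mathcal C$ is compact. Finally $\operatorname{diam}\phi^{-n}\mathcal C\to0$, by \eqref{gap} and Lemma \ref{cone}(ii) if $S_0$ is irrational, and by hyperbolicity otherwise.
\end{proof}

\subsection{Local connecting orbits}

For semiconcave $u$ on $\T^2$, let $\mathcal G(c,u)$ be the set of points $(q,c+du(q))$ at $t=0$, where $q$ ranges over the points of differentiability.

\begin{Lem}\label{step}
Let $c$ be passable and $T>0$. There are $T'$ and a neighbourhood $U$ of $c$ with the following property. For all $c',c''\in U$ and every semiconcave $u$ there is a semiconcave $u'$ such that each point of $\mathcal G(c'',u')$ ends an orbit segment starting in $\mathcal G(c',u)$. This segment consists of four minimizers in $X$, for the class $c'$ or $c''$, with integer durations in $[T,T']$.
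\end{Lem}

\begin{proof}
Take $a_i\in S_i\cap X_0$ and put $d=\hi(a_0,a_1)+\hi(a_1,a_0)>0$. The function $w=\min_x(u(x)+\hi(x,\cdot))$ equals $\min_i(w(a_i)+\hi(a_i,\cdot))$. After relabelling, $w(a_1)+\hi(a_1,a_0)-w(a_0)\ge d/2$. Then $w=w(a_0)+\hi(a_0,\cdot)$ on a neighbourhood of $S_0$ independent of $u$. Similarly $\hi(x,x')=\hi(x,a_1)+\hi(a_1,x')$ for $x,x'$ in a neighbourhood of $S_1$. Inside these neighbourhoods we choose compact sets $U_1,U_2,U_3\subset X_0$ such that:
\begin{itemize}
\item $U_1$ lies in a small ball near $S_0$ and meets $\mathcal K_{01}$;
\item $U_2$ and $U_3$ are neighbourhoods of $S_1\cap X_0$;
\item $\partial U_1$ and $\partial U_2$ avoid $\mathcal K_{01}$, and $\partial U_3$ avoids $\mathcal K_{10}$.
\end{itemize}
This is possible because a compact component of a locally compact space has arbitrarily small compact open neighbourhoods. For $U_1$, use a far backward iterate of one component. For $U_2$, take a compact open set $W\subset\HH_{01}$ containing $\{|\mathfrak t|\le1\}$. Then $(S_1\cap X_0)\cup\bigcup_{n\ge n_0}\phi^nW$ is compact and open in $\mathcal K_{01}\cap X_0$, and is close to $S_1$ for large $n_0$. For $U_3$, use $\HH_{10}$ and backward iterates.

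For $x_4\in X_0$, consider on $U_1\times U_2\times U_3$ the function
\begin{multline*}
w(x_1)+\sum_{i=1}^3\hi(x_i,x_{i+1})=w(a_0)+\big[\hi(a_0,x_1)+\hi(x_1,x_2)+\hi(x_2,a_1)\big]\\
+\big[\hi(a_1,x_3)+\hi(x_3,x_4)\big].
\end{multline*}
The first bracket has minimum $\hi(a_0,a_1)$, attained only with $x_1,x_2\in\mathcal K_{01}$. The second has minimum $\hi(a_1,x_4)$. By property (1) of Section \ref{mather}, it is attained only with $x_3\in\mathcal K_{10}$. So the values on the boundary exceed the minimum by a positive amount independent of $x_4$ and $u$.

Let $A_{c'}(x,x')$ be the least value of $\int(L-c'\cdot\dot q+\alpha(c))\,dt$ over curves from $x$ to $x'$ with integer duration in $[T_1,T']$. It is uniformly as close as we wish to $\hi$, if we take $T_1\ge T$ large, then $T'$ large, then $U$ small. Let $\psi$ be a small affine function on $U_1$ with $d\psi=c''-c'$. Put
\[
u'(q)=\min\Big\{u(x_0)+A_{c'}(x_0,x_1)-\psi(x_1)+\sum_{i=1}^3A_{c''}(x_i,x_{i+1})\Big\},
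\]
over $x_0\in X_0$, $x_i\in U_i$ for $i=1,2,3$, and the lifts $x_4$ of $q$. All minimizers are interior. At an interior minimum of a sum of semiconcave functions, each summand is differentiable. So the momenta match at $x_1,x_2,x_3$, and the initial momentum is $c'+du(x_0)$. The final momentum is $c''+du'(q)$ wherever this exists.
\end{proof}

\section{Proof of the Main Results}

By Propositions \ref{ties} and \ref{pass} and Baire's theorem, there is $H\in\X$ for which every standard class is passable. Proposition \ref{classes} gives a path of such classes tending to $p^-$ and $p^+$ at its ends. If $p^-=p^+$, we follow a tail of the ray outward and then back.

We first show that long minimizers stay close to their class. Suppose that
\[
|H(\theta,c)-h(c)|+|\partial_pH(\theta,c)-\nabla h(c)|^2\le\eta\qquad\text{for all }\theta .
\]
By uniform convexity, $L-c\cdot\dot q+H(\theta,c)\asymp|\dot q-\partial_pH(\theta,c)|^2\asymp|p-c|^2$. On a time window of length $\eta^{-1/2}$, compare a $c$-minimizer with a straight curve of velocity $\nabla h(c)+O(\sqrt\eta)$ having the same ends in $X$. This gives $\int|p-c|^2dt\lesssim\sqrt\eta$. Since $|\dot p|\lesssim1$, every $c$-minimizer of duration at least $\eta^{-1/2}$ has $|p-c|\lesssim\eta^{1/6}$ throughout. Near our path we may take $\eta(c)\asymp K_0^{-1}\dist(c,\{p^\pm\})^{12}$. Then such minimizers satisfy
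\begin{equation}\label{close}
|p-c|\lesssim K_0^{-1/6}\dist(c,\{p^\pm\})^2 .
\end{equation}

Apply Lemma \ref{step} at each point of the path, with $T>\eta(c)^{-1/2}$ and with $U$ so small that this inequality holds on $U$. Choose classes $c_j$, $j\in\Z$, on the path with $c_j\to p^\pm$, such that consecutive ones lie in a common $U$. Start from $\mathcal G(c_{-j},0)$ and apply the lemma $2j$ times. This gives an orbit segment made of minimizers for $c_{-j},\dots,c_j$ in turn. Put the origin of time at the stage $c_0$. The duration of each stage is bounded independently of $j$, so a diagonal subsequence converges to a complete orbit passing through all stages. By \eqref{close}, it lies in $\T^3\times(\D\setminus\{p^\pm\})$, where the cutoff has no effect, and $p(t)\to p^\pm$. The path may equally be followed in reverse.

\begin{proof}[Proof of Theorem \ref{main1}]
Take $F=0$ and $f=P(f^0+g)$. This function vanishes to order $2M$ at $p^\pm$ and is $O(1/K_0)$ on $\T^3_\sigma\times\{|p|<\rho\}$.
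\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Here the lower bound needed on $M$ depends only on $\omega$, and we increase $M$ to meet it. Choose $\sigma<\sigma_1<\sigma_2<\sigma_0$. Since $\hat\omega$ is Diophantine, finitely many Birkhoff steps give an analytic time-periodic change $\Psi$, equal to the identity on $\{p=0\}$, with
\[
H_*^\Psi=h(p)+O(|p|^{6M})
\]
on $\T^3_{\sigma_2}$ times a small ball. The matrix $D^2h(0)$ is the mean of $\partial^2_pH_*(\cdot,0)$. Apply the construction with width $\sigma_1$, and put $f=(P(f^0+g))\circ\Psi^{-1}$. This is holomorphic and $O(1/K_0)$ on $\T^3_\sigma\times\{|p|<\rho\}$, for some $\rho$ independent of $K_0$. Using shorter and shorter tails of the ray gives homoclinic orbits in every neighbourhood of the torus.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
By openness, some rational $3$-space meets $\ker dh(p^+)$ in a plane on which $D^2h(p^+)$ is definite. After a change in $GL(d,\Z)$, it is spanned by $e_1,e_2,e_3$, and $\partial_3h(p^+)\ne0$. Freeze $p_4,\dots,p_d$ at their values at $p^+$. Near $p^+$ the energy level is a graph $p_3=-h_0(p_1,p_2)$ with $D^2h_0$ definite. Choose $p^-$ on it.

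Theorem \ref{main1} applies to $h_0$, after a reversal of time if $h_0$ is concave, and gives $f(q_1,q_2,q_3,p_1,p_2)$. Put $H=h(p+fe_3)$. The actions $p_4,\dots,p_d$ are conserved, and the energy level becomes $p_3+h_0+f=0$. Its orbits are those of $h_0+f$, with $q_3$ as time.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{average}}

Add the action $I$ conjugate to $t$. Call a harmonic \emph{removable} if $l\notin\Lambda$ and $|l|\le N$. Write the Hamiltonian at step $j$ as $I+h_0+W_j+Y_j$, where $Y_j$ collects the removable harmonics. Solve $\{I+h_0,\chi_j\}=-Y_j$, so that $\|\chi_j\|\le\|Y_j\|/\gamma$, and apply the time-one map of $\chi_j$. It preserves $t$.

At each step decrease the radius by $r/(2N)$ and the width by $N^{-2}$. With losses $r'$ and $\varsigma'$, the standard estimate for Lie series \cite{Po} bounds $\operatorname{ad}_\chi^nY/n!$ by $(C\|\chi\|/(r'\varsigma'))^n\|Y\|$. As long as $\|W_j\|+\|Y_j\|\le2\|Y\|$, the new terms therefore have norm
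\[
\lesssim N^3\|Y\|\,\|Y_j\|/(\gamma r),
\]
which is at most $\mu\|Y_j\|/N$ for large $N$. So the induction continues for $N$ steps. At the end, with radius $r/2$ and width $\varsigma-1/N$,
\[
\|Y_N\|\le N^{-N}\|Y\|,\qquad\|W_N-W_0\|\le2\mu\|Y\|/N .
\]
Let $Z$ be the part of $W_N$ with $|l|\le N$, and let $R=W_N-Z+Y_N$. The stated bounds follow, since $e^{|l|/N}\le e$ for $|l|\le N$. Every step is holomorphic in $Y$ and preserves reality. \qed

\subsection{Genericity of condition (N)}

Fix integers $n_0$ and $j$. Consider the fixed points $z$ of $\phi^{n_0}$ whose orbits lie in $\D$ at distance at least $1/j$ from $\partial\D\cup\{p^\pm\}$, and for which $\dist(\phi^iz,z)\ge1/j$ for $0<i<n_0$. They form a compact set, and their nondegeneracy is an open condition on $H$.

At each such point, smooth perturbations supported near a short arc of the orbit move $\phi^{n_0}(z)$ to first order in every direction. By compactness, finitely many perturbations suffice for all these points. Approximate them in $C^2$ by functions $\chi P\gamma_i$, with $\gamma_i$ trigonometric polynomials. Lemma \ref{flex} with large $n$ gives an analytic family $H_a$ in $\X$, through the given Hamiltonian, for which $(z,a)\mapsto\phi_a^{n_0}(z)-z$ is a submersion near the compact set. By Sard's theorem, nondegeneracy holds for some arbitrarily small $a$.

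There are then finitely many such orbits of bounded period, and they depend smoothly on $H$. The derivative of the mean action of an orbit in the direction of a perturbation is minus the mean of that perturbation along it. A bump function near one of two orbits, approximated in the same way, separates their mean actions. Intersecting these countably many open dense conditions gives (N). \qed

\end{document}
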